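\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\LCS}{\operatorname{LCS}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{saynum}[thm]{}
\newtheorem{exmp}[thm]{Example}

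\begin{document}
\title[Saturated algebras on singular log Fano varieties]
{Saturated algebras on log Fano varieties with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

To a log pair $(X,B)$ and a proper morphism $\pi:X\to S$, V.~Shokurov
\cite{Sho2} attached a class of graded algebras of rational functions, the
{\em asymptotically saturated\/} ones. Such an algebra is defined by bounds on
the order of poles along all prime divisors over $X$. It is saturated if
every function which misses these bounds by less than the log discrepancy
belongs to the algebra.

Shokurov's FGA conjecture \cite[Conjecture 4.39]{Sho2} predicts that these
algebras are finitely generated when $(X,B)$ is a Kawamata log terminal (klt)
weak log Fano variety. Induction on dimension leads out of the klt class,
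since it restricts the algebra to a log canonical center, and the pair induced
on the center can have bad singularities. There is accordingly a second
conjecture, known as FGA$^*$ (see \cite{Sho2,Amb3}; we use the conditions as
they appear in \cite{Amb1}). It allows {\em arbitrary\/} singularities, and
assumes instead that the algebra is stable near the locus $\LCS(X,B)$ where
the pair is not klt. This second conjecture is our subject.

Shokurov proved FGA in dimension at most two \cite{Sho2,Cor}, and F.~Ambro
proved it for toric algebras \cite{Amb2}. Ambro also showed that saturation
descends along fibrations, and that the hypotheses of FGA$^*$ pass to
exceptional log canonical centers \cite{Amb1}. The construction of flips by
C.~Hacon and J.~M\textsuperscript{c}Kernan \cite{HM} avoids both conjectures,
by identifying the relevant algebra with an adjoint ring. Adjoint rings are
finitely generated for klt pairs \cite{BCHM}. K.~Hashizume \cite{Has} treats
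$K_X+B+A$ with $A$ ample and arbitrary singularities, when this divisor is
semiample on the non-lc locus and its non-nef locus avoids the non-lc locus.
These theorems concern the full ring of sections of one divisor, whereas a
saturated algebra may a priori impose conditions along infinitely many
valuations. We prove FGA$^*$ in every dimension, in the following stronger
form.

\begin{thm}\label{thm:main}
Let $\pi:X\to S$ be a proper morphism of complex varieties, and let $(X,B)$
be a log pair with arbitrary singularities, where $B$ need not be effective.
Assume one of the following:
\begin{enumerate}
\item $-(K_X+B)$ is $\pi$-nef and $\pi$-big;
\item $B$ is a $\bQ$-divisor and $-(K_X+B)$ is $\pi$-semiample.
\end{enumerate}
Let $R$ be a normal, bounded functional algebra which is asymptotically
saturated with respect to $(X,B)$. Then $R$ is finitely generated if and only
if it is stable near $\LCS(X,B)$.
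\end{thm}

The terms are explained in Definition \ref{defn:alg}. Case (2) includes log
Calabi--Yau pairs. For klt pairs the stability condition is empty. For the
algebra of a Weil divisor, which need not be $\bQ$-Cartier or big, the
theorem gives the following.

\begin{cor}\label{cor:weil}
Let $(X,B)$ be as in Theorem \ref{thm:main}, with $B$ effective. Let $G$ be a
Weil divisor on $X$, some positive multiple of which is Cartier and
$\pi$-generated at every point of $\LCS(X,B)$. Then
$\bigoplus_{i\ge 0}\pi_*\cO_X(iG)$ is finitely generated.
\end{cor}

Section 1 contains the definitions and the published results that we use.
In Section 2 we reduce, following \cite{Amb1}, to algebras which generate the
function field. In Section 3 we show that only prime divisors of log
discrepancy at most one matter. The argument combines Shokurov's use of
Diophantine approximation with a compactness property of valuations.
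Section 4 deals with the non-klt locus. We require sections to vanish to a
small order along it, which produces a klt minimal model, and then use the
Connectedness Lemma to show that the non-klt divisors stay away from the base
locus on that model. Section 5 is an appendix on valuations.

\section{Log pairs and saturated algebras}

We work over $\bC$. Theorem \ref{thm:main} is local on $S$, so after a Stein
factorization we assume that $S=\Spec H^0(X,\cO_X)$. The words nef, big,
ample and semiample are meant over $S$.

\begin{saynum}
A {\em log pair\/} $(X,B)$ consists of a normal variety and an $\bR$-divisor,
with coefficients of any sign, such that $K_X+B$ is $\bR$-Cartier. We write
$a(E;X,B)$ for the log discrepancy of a prime divisor $E$ over $X$. The
closed set $\LCS(X,B)$ is the union of the centers of those $E$ with
$a(E;X,B)\le 0$, and the pair is {\em klt\/} if this set is empty.

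The pair is {\em log smooth\/} if $X$ is smooth and $B$ has simple normal
crossings support. In that case $(X,B-\lfloor B\rfloor)$ is klt. Hence, for
a divisor $C$ and an open set $U\subseteq X$,
\begin{equation}\label{eq:snc}
C\ge\lfloor B\rfloor \text{ on } U\quad\Longrightarrow\quad
\ord_E C+a(E;X,B)>0
\end{equation}
for every $E$ whose center meets $U$.
\end{saynum}

\begin{defn}\label{defn:alg}
A {\em functional algebra\/} is a graded algebra $R=\bigoplus_{i\ge0}R_i$,
where $R_0=H^0(X,\cO_X)$, the $R_i\subset\bC(X)$ are finitely generated
$R_0$-modules, and $R_iR_j\subseteq R_{i+j}$. We disregard the trivial case
$R=R_0$. If $i\ge1$ and $R_i\ne0$, set
$$
d_i(E)=-\frac1i\min\{\ord_Ef;\ 0\ne f\in R_i\},\qquad d(E)=\sup_i d_i(E).
$$
Note that $d_i\le d_{i'}$ if $i\mid i'$. We say that $R$ is
\begin{enumerate}
\item {\em normal\/} if $f\in R_i$ whenever $\ord_Ef+id_i(E)\ge0$ for all $E$;
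\item {\em bounded\/} if there is a Cartier divisor $D$ on a proper
birational model $Y\to X$ such that $R_i\subseteq H^0(Y,iD)$ for all $i$;
\item {\em asymptotically saturated\/}, or just {\em saturated\/}, with
respect to $(X,B)$ if there is $I\ge 1$ with $R_I\ne0$ such that, for
$I\mid j\mid i$ and $f\in\bC(X)^\times$,
$$
\ord_Ef+jd_i(E)+a(E;X,B)>0\ \text{ for all } E
\quad\Longrightarrow\quad f\in R_j;
$$
\item {\em stable near\/} $\LCS(X,B)$ if there are $I\ge1$ and an open set
$U\supseteq\LCS(X,B)$ such that $d(E)=d_I(E)$ whenever the center of $E$
meets $U$.
\end{enumerate}
\end{defn}

In the language of b-divisors, $\mathbf D_i=\sum d_i(E)E$ is the
characteristic sequence of $R$, and (3) reads
$H^0(\lceil\mathbf A(X,B)+j\mathbf D_i\rceil)\subseteq R_j$. All four
properties are preserved when we pass to a {\em truncation\/}
$\bigoplus_iR_{ki}$, or {\em rescale\/} $R_i$ to $f^iR_i$. Saturation is also
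preserved when $B$ increases.

\begin{lem}[Shokurov's Limiting Criterion]\label{lem:limit}
A normal functional algebra is finitely generated if and only if $d=d_i$
for some $i$.
\end{lem}

\begin{proof}
If $R$ is finitely generated, some truncation is generated in degree one, and
so $d=d_i$. Conversely, let $d=d_i$, and let $Y$ be a resolution on which
$R_i$ generates an invertible sheaf $\cO_Y(H)$. Then $R_{ki}=H^0(Y,kH)$ and
$H$ is free, so this truncation is finitely generated. The domain $R$ is
integral over it and the extension of fraction fields is finite. Hence $R$
is a finite module over it.
\end{proof}

\begin{exmp}\label{ex:weil}
Let $B\ge0$, let $G$ be a Weil divisor, and let $R_i=H^0(X,iG)$. This algebra
is normal, and it is bounded on a model which makes $\cO_X(-G)$ invertible.
It is saturated, since $a(P;X,B)\le1$ and $d_i(P)\le\ord_PG$ for every prime
divisor $P\subset X$. On an open set where $mG$ is Cartier and generated by
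global sections we have $d=d_m$. Thus Corollary \ref{cor:weil} follows from
Theorem \ref{thm:main}.
\end{exmp}

\begin{exmp}
Stability is not automatic, even for log canonical Fano curves. Let
$X=\bP^1$, let $B=P$ be a point, and let $R_i=H^0(X,\lfloor it\rfloor P)$ with
$t>0$ irrational. Then $R$ is normal, bounded and saturated, but not finitely
generated.
\end{exmp}

We will use the following four theorems.

\begin{thm}[{\cite[Theorem 0.2, and \S 2 for the relative form]{Amb1}}]
\label{thm:cbf}
Let $g:Y\to Z_0$ be a contraction of smooth varieties which are projective
over $S$. Let $(Y,B)$ be log smooth, with $B$ rational and
$K_Y+B\sim_\bQ0$. Assume that $\LCS(Y,B)$ does not dominate $Z_0$ and that
$g_*\cO_Y(\lceil-B\rceil)$ has rank one. Then every sufficiently high smooth
model $Z$ of $Z_0$ carries a $\bQ$-divisor $\Delta$ such that $-(K_Z+\Delta)$
is nef and, for every prime divisor $P$ over $Z$,
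\begin{equation}\label{eq:disc}
a(P;Z,\Delta)=\min\Big\{\frac{a(Q;Y,B)}{m};\
\ord_Q|_{\bC(Z)}=m\ord_P,\ m\ge1\Big\}.
\end{equation}
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{BCHM}}, with the Base Point Free Theorem]
\label{thm:bchm}
Let $Z$ be smooth and projective over $S$. Let $(Z,\Delta)$ be klt, with
$\Delta$ effective and rational, and let $L\sim_\bQ K_Z+\Delta$ be big. Then
there is a birational contraction $Z\dashrightarrow V$, with $V$
$\bQ$-factorial and projective over $S$, such that the transform $L_V$ is
semiample and $H^0(V,kL_V)=H^0(Z,kL)$ for all sufficiently divisible $k$.
\end{thm}

\begin{thm}[Connectedness Lemma {\cite[5.7]{Sho1}, \cite[17.4]{Kol}}]
\label{thm:conn}
Let $q:W\to V$ be a proper birational morphism onto a normal variety. Let
$(W,\Omega)$ be log smooth, with $\Omega$ rational, $q_*\Omega\ge0$ and
$-(K_W+\Omega)$ $q$-nef. Then $\LCS(W,\Omega)\cap q^{-1}(x)$ is connected
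for every $x\in V$.
\end{thm}

\begin{thm}[{\cite[18.22]{Kol}}]\label{thm:count}
Let $V$ be $\bQ$-factorial, and let $B_i$ be prime divisors through a point
$x$. If $b_i\ge0$ and $(V,\sum b_iB_i)$ is log canonical at $x$, then
$\sum b_i\le\dim V$.
\end{thm}

\section{Reduction to birational algebras}

\begin{defn}\label{defn:std}
A triple $(Z,\Delta,R)$ is {\em standard\/} if the following hold.
\begin{enumerate}
\item $Z$ is projective over $S$, the pair $(Z,\Delta=\sum b_PP)$ is log
smooth with rational coefficients, and $M=-(K_Z+\Delta)$ is nef. The
components with $0<b_P<1$ are pairwise disjoint.
\item $R$ is a normal, bounded functional algebra on $Z$, saturated with
respect to $(Z,\Delta)$ with $I=1$. The module $R_1$ contains $1$, generates
the field $\bC(Z)$, and generates an invertible sheaf $\cO_Z(H)$.
\item The following two unions of prime divisors of $Z$ are disjoint:
$$
\Lambda=\bigcup_{b_P\ge1}P,\qquad T=\bigcup_{d(P)>d_1(P)}P.
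$$
\end{enumerate}
\end{defn}

By boundedness $T$ has finitely many components. The divisor $H$ is free and
big, and $H^0(Z,iH)\subseteq R_i$ by normality. On $Z\setminus T$ the module
$R_i$ generates $\cO_Z(iH)$, so
\begin{equation}\label{eq:offT}
d_i(E)=d(E)=\ord_EH\quad\text{if the center of $E$ is not contained in $T$.}
\end{equation}

\begin{prop}\label{prop:red}
In the situation of Theorem \ref{thm:main}, let $R$ be stable near
$\LCS(X,B)$. Then either $R$ is finitely generated, or a rescaled truncation
of $R$ belongs to a standard triple.
\end{prop}

\begin{proof}
Steps 2 and 3 follow the descent of saturation in \cite{Amb1}.

{\em Step 1.} Replace $(X,B)$ by its crepant pullback $(Y,B)$ to a resolution
which is projective over $S$, and replace the open set $U$ of Definition
\ref{defn:alg}(4) by its preimage. If $-(K_Y+B)$ is nef and big, Kodaira's
lemma allows us to increase $B$ slightly, without changing $\LCS(Y,B)$, so
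that $B$ becomes rational and $-(K_Y+B)$ ample. Thus we may assume that $B$
is rational and $-(K_Y+B)$ is semiample. Add to $B$ a general member of
$|-k(K_Y+B)|$ with coefficient $1/k$, where $k$ is large and divisible. Now
$K_Y+B\sim_\bQ0$, and still $\LCS(Y,B)\subseteq U$.

After truncating and rescaling, we have $1\in R_1$, and $I=1$ in Definition
\ref{defn:alg}(3),(4). The $R_i$ increase and generate a subfield
$\bF\subseteq\bC(Y)$, which is finitely generated over $\bC$. After one more
truncation, $R_1$ generates $\bF$. If $\bF=\bC$, then $d=d_1=0$. Otherwise,
choose a smooth model $Z_0$ of $\bF$, projective over $S$, on which $R_1$
generates an invertible sheaf $\cO(H)$. Then $H$ is free and big. Blowing up
$Y$, we obtain a morphism $g:Y\to Z_0$ with $(Y,B)$ log smooth.

Suppose that a component $Q$ of $\LCS(Y,B)$ dominates $Z_0$. For
$0\ne f\in R_i$, the pullback of $(f)+iH$ is effective on $U\supseteq Q$,
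hence on $Q$. Since $Q\to Z_0$ is surjective, $(f)+iH\ge0$. So $d=d_1$, and
$R$ is finitely generated. From now on $\LCS(Y,B)$ does not dominate $Z_0$.

{\em Step 2.} Let $\cG=g_*\cO_Y(\lceil-B\rceil)$. By \eqref{eq:snc} and
saturation,
$$
H^0(Z_0,\cG(kH))\subseteq R_k\subseteq\bF .
$$
Since $H$ is big, these sections span the generic stalk of $\cG$ for suitable
$k$. That stalk contains the generic stalk of $g_*\cO_Y$, because
$\lceil-B\rceil\ge0$ over the generic point. Hence both stalks equal $\bF$.
So $g$ is a contraction and Theorem \ref{thm:cbf} applies.

Choose $(Z,\Delta)$ log smooth, projective over $S$, and so high that the
main component $Y^\flat$ of $Y\times_{Z_0}Z$ is flat over $Z$. Flatness
persists on higher models. After repeatedly blowing up intersections of two
components with coefficients in $(0,1)$, these components become disjoint
\cite[2.36]{KM}. This gives Definition \ref{defn:std}(1).

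{\em Step 3.} Let $Q$ be a prime divisor over $Y$. If $\ord_Q$ is trivial on
$\bF$, then $d_i(Q)=0$ and $a(Q;Y,B)>0$. Otherwise $\ord_Q|_\bF=m\ord_P$ for
a prime divisor $P$ over $Z$, and
$$
d_i(Q)=md_i(P),\qquad a(Q;Y,B)\ge m\,a(P;Z,\Delta).
$$
Therefore $R$ is normal on $Z$ and saturated with respect to $(Z,\Delta)$.
It is bounded on $Z$, since every prime divisor of $Z$ is dominated by a prime
divisor of a fixed resolution of $Y^\flat$. This gives Definition
\ref{defn:std}(2).

{\em Step 4.} Let $U^\flat\subseteq Y^\flat$ be the preimage of $U$. Its image
$U_Z\subseteq Z$ is open by flatness. Let $P$ be a component of $\Lambda$. By
\eqref{eq:disc}, some $Q$ with $a(Q;Y,B)\le0$ restricts to a positive multiple
of $\ord_P$. The center of $Q$ on $Y^\flat$ lies in $U^\flat$ and maps onto
$P$. Thus $\Lambda\subseteq U_Z$.

If a prime divisor $P\subset Z$ meets $U_Z$, then by flatness it is dominated
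by a prime divisor $Q$ of the normalization of $U^\flat$. From $d(Q)=d_1(Q)$
we get $d(P)=d_1(P)$. Thus $T\cap U_Z=\emptyset$, which gives Definition
\ref{defn:std}(3).
\end{proof}

\section{The divisors which define a saturated algebra}

In this section and the next, $(Z,\Delta,R)$ is a standard triple.

\begin{notation}
Set
$$
\Theta=\sum_{b_P\ge1}b_PP,\qquad \Delta'=\Delta-\Theta,\qquad
a'(E)=a(E;Z,\Delta').
$$
The pair $(Z,\Delta')$ is klt. Let $\cE$ be the set of prime divisors
$P\subset Z$ such that $b_P\ge0$ and $d(P)\in\bQ$. It contains the components
of $\Lambda$. The prime divisors of $Z$ outside $\cE$ are components of
$\Delta$ or of $T$.

Let $\Gamma=\bC(Z)^\times\times\bZ$, written additively, and call $j$ the
degree of $(f,j)$. Let $\cP\subset\Gamma$ be the submonoid formed by $0$ and
the pairs $(f,j)$ with $j\ge1$ and $f\in R_j$. It generates the group
$\Gamma$. Put
$$
u_E(f,j)=\ord_Ef+jd(E).
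$$
\end{notation}

\begin{saynum}
Let $\cV$ be the compact space of valuations attached to $(Z,\Delta')$ in
Section 5. It contains $0$ and every $\ord_E/a'(E)$. Since $1\in R_1$ and $R$
is bounded, there is a constant $\kappa$ with
$0\le d_i(E)\le d(E)\le\kappa a'(E)$. Define compact sets
$$
\cC_i=\{(v,t)\in\cV\times[0,\kappa];\ v(f)+it\ge0\text{ for }0\ne f\in R_i\},
\qquad \cC=\bigcap_{i\ge1}\cC_i .
$$
We have $\cC_{i'}\subseteq\cC_i$ if $i\mid i'$. We view $\ell=(v,t)$ as the
linear form $(f,j)\mapsto v(f)+jt$ on $\Gamma\otimes\bR$, and set
$$
\rho(\gamma)=\max_{\ell\in\cC}\,(-\ell(\gamma)).
$$
The function $\rho$ is nonnegative and sublinear, and it vanishes on $\cP$.
Since $u_E/a'(E)\in\cC$, the equality $\rho(\gamma)=0$ implies
$u_E(\gamma)\ge0$ for all $E$.
\end{saynum}

\begin{lem}\label{lem:gap}
Let $\gamma\in\Gamma$ have positive degree. Assume that $\rho(\gamma)<1$, and
that $u_P(\gamma)\ge b_P$ for each component $P$ of $\Lambda$. Then
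$\gamma\in\cP$.
\end{lem}

\begin{proof}
Write $\gamma=(f,j)$. By compactness, $\ell(\gamma)>-1$ on $\cC_i$ for some
multiple $i$ of $j$. Since $(\ord_E,d_i(E))/a'(E)\in\cC_i$, we obtain
\begin{equation}\label{eq:gap}
\ord_Ef+jd_i(E)+a'(E)>0\quad\text{for all }E.
\end{equation}
By saturation it suffices to prove this with $a(E;Z,\Delta)$ in place of
$a'(E)$. The two numbers agree unless the center of $E$ lies in $\Lambda$.

On $Z\setminus T$ we have $(f)+jH\ge\lfloor\Delta\rfloor$. Indeed, this is
our assumption along the components of $\Lambda$, and it follows from
\eqref{eq:gap} along the other prime divisors. For $E$ centered in
$\Lambda\subseteq Z\setminus T$, we conclude by \eqref{eq:snc} and
\eqref{eq:offT}.
\end{proof}

\begin{saynum}(Localization)\label{say:loc}
Call $h\in\cP$ {\em good\/} if it has positive degree and $u_P(h)>0$ for each
component $P$ of $\Lambda$. Good elements exist because $H$ is big. For a
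submonoid $\Phi\subseteq\cP$ containing a good element, set
$$
\cC_\Phi=\{\ell\in\cC;\ \ell|_\Phi=0\},\qquad
\rho_\Phi(\gamma)=\max_{\ell\in\cC_\Phi}(-\ell(\gamma)).
$$
Then
\begin{equation}\label{eq:inf}
\rho_\Phi(\gamma)=\inf_{\varphi\in\Phi}\rho(\gamma+\varphi).
\end{equation}
The inequality $\le$ is clear. For the converse, let $r>\rho_\Phi(\gamma)$.
The compact set $\{\ell\in\cC;\ -\ell(\gamma)\ge r\}$ misses $\cC_\Phi$, so
some $\varphi\in\Phi$ is strictly positive on it. Then
$\rho(\gamma+k\varphi)\le r$ for $k\gg0$.

After adding a large multiple of a good element, we can apply Lemma
\ref{lem:gap}. Thus, for every $\gamma\in\Gamma$,
\begin{equation}\label{eq:G}
\rho_\Phi(\gamma)<1\ \Longrightarrow\
\gamma+\varphi\in\cP\text{ for some }\varphi\in\Phi\ \Longrightarrow\
\rho_\Phi(\gamma)=0.
\end{equation}
\end{saynum}

The next statement should be compared with the toric results of \cite{Amb2},
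and with the description of restricted algebras in \cite{HM}.

\begin{thm}\label{thm:struct}
Let $\gamma\in\Gamma$ have positive degree. If $u_P(\gamma)\ge0$ for all
$P\in\cE$, then $\rho(\gamma)=0$. In particular $u_E(\gamma)\ge0$ for every
prime divisor $E$ over $Z$.
\end{thm}

\begin{proof}
Suppose that $\rho(\gamma)>0$.

{\em Step 1. There is a monoid $\Phi$ as in \ref{say:loc} with
$\rho_\Phi(\gamma)\ge1$.}
Let $h$ be good. Let $c\ge0$ be the largest real number with
$\rho(h+c\gamma)=0$; it exists because $\rho(\gamma)>0$. For integers $p\ge0$
and $q\gg0$, we have $u_P(qh+p\gamma)\ge b_P$ for each component $P$ of
$\Lambda$.

If $c$ is irrational, we can choose such $p,q$ with $0<p-qc<1/\rho(\gamma)$.
Then
$$
0<\rho(qh+p\gamma)\le(p-qc)\rho(\gamma)<1,
$$
which contradicts Lemma \ref{lem:gap}. So $c=p/q$, where we take $q\gg0$.
By the same lemma $\gamma_0=qh+p\gamma$ lies in $\cP$, and it is good.

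Let $\Phi$ be generated by $\gamma_0$. If $\rho_\Phi(\gamma)<1$, then
$\gamma+k\gamma_0\in\cP$ for some $k\ge1$ by \eqref{eq:G}. This contradicts
the maximality of $c$.

{\em Step 2.} By \eqref{eq:inf} and Zorn's lemma, we may enlarge $\Phi$ to a
submonoid of $\cP$ which is maximal subject to $\rho_\Phi(\gamma)\ge1$. We
claim that for every $h\in\cP$ there is $c\ge0$ such that
\begin{equation}\label{eq:prop}
\ell(h)=-c\,\ell(\gamma)\quad\text{for all }\ell\in\cC_\Phi .
\end{equation}
Let $c\ge0$ be the largest number with $\rho_\Phi(h+c\gamma)=0$. The
approximation argument of Step 1, now using \eqref{eq:G}, shows that $c=p/q$
is rational. By \eqref{eq:G}, $\gamma_1=qh+p\gamma+\varphi$ lies in $\cP$ for
some $\varphi\in\Phi$. Let $\Phi'$ be generated by $\Phi$ and $\gamma_1$.

If $\rho_{\Phi'}(\gamma)<1$, then $\gamma+k\gamma_1+\varphi'\in\cP$ for some
$k\ge1$ and $\varphi'\in\Phi$. This gives $\rho_\Phi(kqh+(kp+1)\gamma)=0$,
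against the maximality of $c$. So $\Phi'=\Phi$ by the maximality of $\Phi$.
Hence every $\ell\in\cC_\Phi$ vanishes on $\gamma_1$, which proves
\eqref{eq:prop}.

{\em Step 3.} Choose $\ell_0=(v,t)\in\cC_\Phi$ with
$\ell_0(\gamma)=-\rho_\Phi(\gamma)<0$. The monoid $\cP$ generates $\Gamma$,
and the elements of $\cC$ are nonnegative on it. So \eqref{eq:prop} shows
that $\cC_\Phi\subseteq[0,1]\cdot\ell_0$, that is,
$\rho_\Phi=\max(0,-\ell_0)$. By \eqref{eq:G}, the group $\ell_0(\Gamma)$ does
not meet the interval $(-1,0)$.

The valuation $v$ is nontrivial, because $t\ge0$ and $\ell_0(\gamma)<0$.
Hence its value group is $\delta\bZ$ with $\delta\ge1$. By Lemma
\ref{lem:val}, $v=\delta\ord_P$ for a prime divisor $P\subset Z$ with
$a'(P)\le1$. In particular $b_P\ge0$.

Since $\ell_0\ge0$ on $\cP$, we have $t/\delta\ge d(P)$. Write
$\gamma_0=(f_0,j_0)$. Since $\ell_0(\gamma_0)=0$, we also have
$t/\delta=-\ord_P(f_0)/j_0\le d(P)$. Therefore $d(P)$ is rational and
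$\ell_0=\delta u_P$. So $P\in\cE$ and $u_P(\gamma)<0$, a contradiction.
\end{proof}

\section{Minimal models and the Connectedness Lemma}

\begin{notation}
Define a $\bQ$-divisor $G$ on $Z$ as follows. Its coefficient at $P$ is
$d(P)$ if this number is rational, and is some larger rational number
otherwise. Then
$$
G=H+F,\qquad F\ge0,\qquad \Supp F=T,
$$
and $G$ is big. Fix $I\ge1$ such that $IG$ is integral. For $I\mid m$, set
$$
e_m(E)=-\frac1m\min\{\ord_Ef;\ 0\ne f\in H^0(Z,mG)\}.
$$
We have $R_m\subseteq H^0(Z,mG)$. Together with Theorem \ref{thm:struct},
this gives $d_m\le e_m\le d$.
\end{notation}

The following estimate is standard (cf.\ \cite[11.2.21]{Laz}).

\begin{lem}\label{lem:approx}
There is an effective divisor $N_0$ on $Z$ such that
$d(E)-e_m(E)\le\ord_E(N_0)/m$ for all $E$ and all large multiples $m$ of $I$.
\end{lem}

\begin{proof}
Let $\mathfrak b_m$ be the base ideal of $|mG|$, so that
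$\ord_E\mathfrak b_m=m(\ord_EG-e_m(E))$. Let $\cJ_m=\cJ(\|mG\|)$ be the
asymptotic multiplier ideal. Subadditivity gives
$\mathfrak b_{km}\subseteq\cJ_m^k$ for all $k$, and hence
$$
\ord_E\cJ_m\le m(\ord_EG-d(E)).
$$
Let $A$ be very ample and $A_0=K_Z+(\dim Z+1)A$. By Nadel vanishing and
Castelnuovo--Mumford regularity over the affine base $S$, the sheaf
$\cJ_m(mG+A_0)$ is globally generated \cite[\S 11.2]{Laz}. Choose a multiple
$m_0$ of $I$ with $m_0G\sim A_0+N_0$ and $N_0\ge0$. For $m>m_0$ we get
$\cJ_{m-m_0}\cdot\cO_Z(-N_0)\subseteq\mathfrak b_m$. Since
$d(E)\le\ord_EG$, the claim follows.
\end{proof}

\begin{prop}\label{prop:model}
Let $c$ be a positive integer such that $L=cG-\Theta$ is big. Then there is a
birational contraction $Z\dashrightarrow V$, with $V$ $\bQ$-factorial and
projective over $S$, such that
\begin{enumerate}
\item every prime divisor of $V$ belongs to $\cE$;
\item $L_V$ is semiample, and $H^0(V,kL_V)=H^0(Z,kL)$ for all sufficiently
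divisible $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $m$ as in Lemma \ref{lem:approx}, so large that
$(Z,\Delta'+\frac cmN_0)$ is klt. Let $\nu:Z'\to Z$ be a projective log
resolution of $\Delta$, $T$, $N_0$ and $|mG|$. The $\bQ$-divisor
$D=\sum_{P\subset Z'}e_m(P)P$ is semiample and big. Define a $\bQ$-divisor
$F'$ on $Z'$ by
$$
\ord_PF'=
\begin{cases}
d(P)-e_m(P)&\text{if }P\in\cE,\\
\ord_P(N_0)/m&\text{otherwise.}
\end{cases}
$$
Then $0\le F'\le\frac1m\nu^*N_0$. The coefficient of $D+F'$ at $P$ is at
least $d(P)$, with equality if $P\in\cE$.

Define $\Xi$ by $K_{Z'}+\Xi=\nu^*(K_Z+\Delta')+cF'$. It has simple normal
crossings support and coefficients less than $1$. Write $\Xi=\Xi^+-\Xi^-$,
where the two parts are effective without common components. Let $\Sigma$
be the sum of the finitely many prime divisors of $Z'$ which are not in
$\cE$. Note that $\Sigma$ contains the $\nu$-exceptional divisors and the
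components of $\Xi^-$. For a small rational $\eta>0$, put
\begin{align*}
L'&=c(D+F')-\nu^*\Theta+\Xi^-+\eta\Sigma\\
&=K_{Z'}+\Xi^++\eta\Sigma+(\nu^*M+cD).
\end{align*}
The pair $(Z',\Xi^++\eta\Sigma)$ is klt, and $\nu^*M+cD$ is nef and big.
Hence $L'$ is $\bQ$-linearly equivalent to the log canonical divisor of a klt
pair with effective rational boundary.

Let $k$ be sufficiently divisible. For $f\in\bC(Z)^\times$, consider the
inequality
\begin{equation}\label{eq:star}
\ord_Ef+kc\,d(E)\ge k\ord_E\Theta .
\end{equation}
If $f$ is a section of $kL$ or of $kL'$, then \eqref{eq:star} holds for
$E\in\cE$. By Theorem \ref{thm:struct} it holds whenever the center of $E$ is
not contained in $\Lambda$. So it holds for all prime divisors of $Z$, and by
\eqref{eq:offT} it then holds also for $E$ centered in $\Lambda$. Conversely,
if \eqref{eq:star} holds for all $E$, then $f$ is a section of $kL$, and also
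a section of $kL'$ vanishing along $\Sigma$.

Thus $H^0(Z',kL')=H^0(Z,kL)$, and $\Sigma$ lies in the stable base locus of
$L'$. Let $V$ be the model given by Theorem \ref{thm:bchm} for $L'$. Since
$L'_V$ is semiample, all components of $\Sigma$ are contracted. This gives
(1). Finally $L'_V=L_V$, because $L$ and $L'$ have the same coefficients
along $\cE$. This gives (2).
\end{proof}

The model $V$ depends on $c$, and the map $Z\dashrightarrow V$ may modify
curves which join $T$ to $\Lambda$. We now show that for large $c$ it still
keeps the base locus away from $\Theta$.

Let $r=2\dim Z+1$. Choose general $f_1,\dots,f_r\in H^0(Z,IH)\subseteq R_I$,
and set
$$
C_l=(f_l)+IG,\qquad C=\frac12\sum_{l=1}^rC_l .
$$
Each $C_l$ is an effective integral divisor, the sum of $IF$ and a general
member of the free system $|IH|$. By Bertini's theorem, $(Z,\Delta'+C)$ is
klt outside $T$.

\begin{thm}\label{thm:sep}
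If $c$ is sufficiently large, then on the model $V$ of Proposition
\ref{prop:model} the divisors $\Theta_V,C_{1,V},\dots,C_{r,V}$ have no common
point.
\end{thm}

\begin{proof}
Since $G$ is big, we can write $G\sim_\bQ\delta\Theta+N_1$, with $\delta>0$
rational and $N_1\ge0$. Choose $c\ge2/\delta$ so large that, for
$\epsilon=rI/(c\delta)$,
\begin{equation}\label{eq:klt}
(Z,\Delta'+C+\epsilon N_1)\ \text{ is klt outside } T .
\end{equation}
Then $L$ is big. Let $p:W\to Z$ and $q:W\to V$ be a common resolution, on
which the exceptional divisors and the transforms of $\Delta$ and $C$ have
simple normal crossings.

{\em Step 1. Comparison of pullbacks.}
Proposition \ref{prop:model}(2) gives $q^*L_V\le p^*L$. The same inequality
holds for any $\bQ$-divisor which is $\bQ$-linearly equivalent to $L$. Apply
it to $(c\delta-1)\Theta+cN_1$, and discard the effective divisor
$cq^*N_{1,V}$. We obtain
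$$
q^*\Theta_V-p^*\Theta\le\frac{c}{c\delta-1}\,p^*N_1\le\frac2\delta\,p^*N_1 .
$$
Since $cG=L+\Theta$, it follows that
$q^*G_V-p^*G\le\frac{2}{c\delta}p^*N_1$. As $C\sim_\bQ\frac{rI}{2}G$, we get
\begin{equation}\label{eq:upper}
q^*C_V\le p^*(C+\epsilon N_1).
\end{equation}
In the other direction, the inclusion $R_1\subseteq H^0(V,G_V)$ gives
$q^*G_V\ge p^*H$. Therefore
\begin{equation}\label{eq:lower}
q^*\Theta_V=cq^*G_V-q^*L_V\ge p^*(cH-L)=p^*(\Theta-cF).
\end{equation}

{\em Step 2. Two boundaries on $W$.}
Write $K_W+\Delta_W=p^*(K_Z+\Delta)$, and set
$$
\Omega=\Delta_W+q^*C_V,\qquad \Omega'=\Omega-q^*\Theta_V\le\Omega .
$$
By \eqref{eq:upper}, $\Omega$ is at most the crepant pullback of
$\Delta+C+\epsilon N_1$. By \eqref{eq:upper} and \eqref{eq:lower}, over
$Z\setminus T$ the divisor $\Omega'$ is at most the crepant pullback of
$\Delta'+C+\epsilon N_1$. So \eqref{eq:klt} gives
\begin{equation}\label{eq:two}
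\LCS(W,\Omega)\subseteq p^{-1}(\Lambda)\sqcup p^{-1}(T),\qquad
\LCS(W,\Omega')\subseteq p^{-1}(T).
\end{equation}
By Proposition \ref{prop:model}(1), the divisors $\Delta'_V$ and
$q_*\Omega=\Delta_V+C_V$ are effective. Moreover
$-(K_W+\Omega)=p^*M-q^*C_V$ is $q$-nef. By Theorem \ref{thm:conn}, the set
$\LCS(W,\Omega)\cap q^{-1}(x)$ is connected for each $x\in V$.

{\em Step 3.} Suppose that $x$ lies on $\Theta_V$ and on every $C_{l,V}$.
Take a component of $\Theta_V$ through $x$. Its strict transform on $W$ meets
$q^{-1}(x)$ and lies in $\LCS(W,\Omega)\cap p^{-1}(\Lambda)$.

On the other hand, the coefficients of $C_V$ along the components through $x$
add up to at least $r/2>\dim V$. By Theorem \ref{thm:count}, the pair
$(V,\Delta'_V+C_V)$ is not log canonical at $x$. The Negativity Lemma gives
$p^*M\le q^*M_V$, which is equivalent to
$$
K_W+\Omega'\ge q^*(K_V+\Delta'_V+C_V).
$$
Hence $q^{-1}(x)$ meets $\LCS(W,\Omega')$, and this set lies in
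$\LCS(W,\Omega)\cap p^{-1}(T)$.

So $\LCS(W,\Omega)\cap q^{-1}(x)$ meets both of the disjoint closed sets
$p^{-1}(\Lambda)$ and $p^{-1}(T)$. By \eqref{eq:two} it is disconnected,
contrary to Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A finitely generated algebra is stable by Lemma \ref{lem:limit}. For the
converse, by Lemma \ref{lem:limit} and Proposition \ref{prop:red} it suffices
to show that $d=d_i$ for some $i$, for a standard triple $(Z,\Delta,R)$.

Take $c$ and $V$ as in Theorem \ref{thm:sep}. Choose a multiple $k$ of $I$
such that $kL_V$ is Cartier and generated by $H^0(Z,kL)$, and put $i=kc$. If
$0\ne f\in H^0(Z,kL)$, then $\rho(f,i)=0$ by Theorem \ref{thm:struct}, and
$u_P(f,i)\ge kb_P$ for each component $P$ of $\Lambda$. By Lemma
\ref{lem:gap},
$$
H^0(Z,kL)\subseteq R_i .
$$

Let $E$ be a prime divisor over $V$. By Theorem \ref{thm:sep}, either
$\ord_E\Theta_V=0$, or $\ord_EC_{l,V}=0$ for some $l$. In the first case some
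$f\in H^0(Z,kL)$ has $\ord_Ef=-i\ord_EG_V$. In the second case
$\ord_Ef_l=-I\ord_EG_V$. In both cases $d_i(E)\ge\ord_EG_V$.

Finally, $R_j\subseteq H^0(V,jG_V)$ for all $j$, so $d(E)\le\ord_EG_V$.
Therefore $d=d_i$.
\end{proof}

\section{Appendix on valuations}

Let $Z$ be smooth and projective over the affine variety $S$. Let
$(Z,\Delta')$ be log smooth and klt, and assume that the components of
$\Delta'$ with positive coefficient are pairwise disjoint. Write
$a'(E)=a(E;Z,\Delta')$. We need only an elementary form of the compactness of
valuations with bounded log discrepancy; see \cite{JM} for the general theory.

\begin{saynum}
Every effective divisor $N$ has positive log canonical threshold with respect
to $(Z,\Delta')$. Hence $\ord_E(N)/a'(E)$ is bounded independently of $E$, and
so is $|\ord_Ef|/a'(E)$ for each $f\in\bC(Z)^\times$. Let $\cV$ be the closure
of
$$
\{0\}\cup\{\ord_E/a'(E);\ E\text{ a prime divisor over }Z\}
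$$
in the space of functions $\bC(Z)^\times\to\bR$, with the topology of
pointwise convergence. It is compact by Tychonoff's theorem.

Each $v\in\cV$ is a real valuation, possibly trivial, which is nonnegative on
$H^0(S,\cO_S)$. So it has a center on $Z$. For a nonzero ideal sheaf
$\mathfrak c$, the function $v\mapsto v(\mathfrak c)$ is continuous on $\cV$.
Indeed, choose a divisor $A$ such that $\mathfrak c(A)$ and $\cO_Z(A)$ are
generated by finitely many sections $g_\alpha$ and $h_\beta$ respectively.
Then $v(\mathfrak c)=\min v(g_\alpha)-\min v(h_\beta)$.
\end{saynum}

\begin{lem}\label{lem:val}
Let $v\in\cV$ have value group $\delta\bZ$, with $\delta\ge1$. Then
$v=\delta\ord_P$ for a prime divisor $P\subset Z$ with $a'(P)\le1$.
\end{lem}

\begin{proof}
Let $P\subsetneq Z$ be the center of $v$, and let $\mathfrak c$ be its ideal.
Choose $b\in[0,1)$ which bounds the coefficients of $\Delta'$ from above. Put
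$\mu=a'(P)$ if $P$ is a divisor, and $\mu=2-b>1$ otherwise.

There is an open set $Z^\circ$ meeting $P$ such that
$a'(E)\ge\mu\ord_E\mathfrak c$ whenever the center of $E$ meets $Z^\circ$.
This is clear if $P$ is a divisor. Otherwise, near a general point of $P$ we
can choose $x,y\in\mathfrak c$ which are part of a system of local
coordinates and satisfy $\Delta'\le b\cdot(x)$. Then
$a'(E)\ge(1-b)\ord_Ex+\ord_Ey$.

Let $\mathfrak e$ be the ideal of $Z\setminus Z^\circ$. For a large constant
$\lambda$, we have
$$
a'(E)\ge\mu\ord_E\mathfrak c-\lambda\ord_E\mathfrak e\quad\text{for all }E,
$$
since it is enough to check this on the finitely many relevant divisors of
one log resolution of $\Delta'$, $\mathfrak c$ and $\mathfrak e$. By
continuity, and because $v(\mathfrak e)=0$,
$$
1\ge\mu\,v(\mathfrak c)\ge\mu\delta\ge\mu .
$$
So $P$ is a divisor and $a'(P)\le1$. The valuation $v$ dominates the discrete
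valuation ring of $P$, hence $v=\delta\ord_P$.
\end{proof}

\end{document}
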